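\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Gm}{\mathbf{G}_{\mathrm m}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gq}{\mathfrak{q}}

\begin{document}

\title[Greatest common divisors in higher dimension]
{The Bugeaud--Corvaja--Zannier bound\\ in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For multiplicatively independent integers $a,b\ge2$, the ring
$\Z/(a^N-1,b^N-1)$ has order $\exp(o(N))$.
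Campagna, Dill and Wilms conjectured that bounds of this kind exist for
subschemes of $\Gm^n$ of every dimension.

We prove such a bound for the isolated points, counted with multiplicity,
of the intersection of an arithmetic variety of any dimension with any
subgroup scheme that it is unlikely to meet.
If the variety lies in no translate of a proper subtorus, we obtain an
effective power saving.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
If $a,b\ge 2$ are multiplicatively independent integers, the greatest common
divisor of $a^N-1$ and $b^N-1$ is $\exp(o(N))$.
Bugeaud, Corvaja and Zannier \cite{BCZ} derived this in 2003 from the Subspace
Theorem, and Corvaja and Zannier \cite{CZ05} extended it to pairs of
$S$-units in a number field.
Geometrically, two equations are imposed on the one-dimensional scheme
$\Spec\Z$, and the surplus equation makes the intersection smaller than a
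height estimate would predict.

Campagna, Dill and Wilms \cite[Conjecture 5.1]{CDW} conjectured that this
phenomenon persists in higher dimension.
As an open test case \cite[Problem 1]{CDW} they single out the line
$(X,X+1,X-1)$ in $\Gm^3$ over $\Z$, which meets the $N$-torsion subgroup in
the spectrum of the finite ring
\[
R_N=\Z[X]\big/\bigl(X^N-1,\ (X+1)^N-1,\ (X-1)^N-1\bigr).
\]
Resultants give $\log\#R_N\ll N^2$, and the difficulty is to gain anything
from the presence of a third equation.

We use the following normalization of the general question.
Let $A\supset\Z$ be a finitely generated domain of Krull dimension $r+1$, and
let $x_1,\dots,x_n\in A^*$ be multiplicatively independent.
One may think of $A$ as the coordinate ring of a flat integral subscheme of
$\Gm^n$ over a ring of integers that lies in no proper subgroup.
A \emph{monomial} is an element
$x^\lambda=\prod_i x_i^{\lambda_i}$ with $\lambda\in\Z^n$, and its
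\emph{complexity} is $|\lambda|=\max_i|\lambda_i|$.
For an ideal $I\subset A$ we put
\[
\nu(I)=\sum_\gm\log\#(A_\gm/IA_\gm),
\]
with $\gm$ ranging over the closed points that are isolated in $\Spec A/I$.
If $A/I$ is finite, we simply have $\nu(I)=\log\#(A/I)$.

Now take multiplicatively independent monomials $u_1,\dots,u_t$ of
complexity at most $C\ge2$, and let
\begin{equation}
\label{ideal}
I=(u_1-1,\dots,u_t-1)
\end{equation}
be the ideal of the corresponding subgroup scheme.
The arithmetic B\'ezout theorem yields $\nu(I)\ll C^{r+1}$, and for $t=r+1$
this cannot be improved in general.
For larger $t$ the intersection is \emph{unlikely}, and we have the following
result.

\begin{theorem}
\label{thm:main}
Given $A$, $x_1,\dots,x_n$ and $\varepsilon>0$, there exists $C_0$ such that
all ideals \eqref{ideal} with $t\ge r+2$ and $C\ge C_0$ satisfy
\[
\nu(I)\le\varepsilon\, C^{r+1}.
\]
\end{theorem}

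\noindent
For $r=0$ this is the theorem of Corvaja and Zannier, which is ineffective.
In higher dimension, ineffectivity can only come from monomials that are
\emph{constant}, i.e., algebraic over $\Q$.

\begin{theorem}
\label{thm:power}
Suppose that no monomial $x^\lambda$ with $\lambda\ne0$ is constant.
Then all ideals \eqref{ideal} with $t\ge r+2$ satisfy
\[
\nu(I)\ll C^{r+1-\eta}\log C
\qquad\text{for }\ \eta=\frac1{(r+2)^2+1},
\]
with an effective implied constant that depends only on $A$ and
$x_1,\dots,x_n$.
\end{theorem}

\noindent
In particular, we obtain a power saving in the test case.

\begin{corollary}
\label{cor:line}
For $N\ge2$ we have $\log\#R_N\ll N^{19/10}\log N$.
\end{corollary}

\noindent
Our results concern isolated points only, and say nothing about components
of positive dimension.
For the status of the problem we rely on \cite{CDW}; we have not checked
separately whether these bounds have been obtained since.

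The proofs use a derivation of $A$, so the method starts at $r=1$.
It descends from Stepanov's method, which was applied to points of small
order on curves over a single finite field by Garcia and Voloch \cite{GV} and
by Heath-Brown and Konyagin \cite{HBK}, and from the Wronskian estimates for
greatest common divisors over function fields of Corvaja and Zannier
\cite{CZ08}.
We construct auxiliary functions over $\Z$, so that they serve all primes at
once.
They are the entries of $t$ eigenvector equations, and this gives enough
control of their common zeroes to do without a zero estimate.

Section \ref{S:bezout} contains the form of B\'ezout's theorem that we need.
In Section \ref{S:thick} we thicken the intersection by a factor $m$ at the
cost of multiplying the size of its equations by $k$.
With $r+2$ units one can usually take $m=k^{r+2}$, whereas the B\'ezout bound
grows by a factor $k^{r+1}$ only.
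This leads to Theorem \ref{thm:power} in Section~\ref{S:power}.
Section \ref{S:constants} deals with constant monomials, using theorems of
Laurent and Levin, and Section \ref{S:examples} gives examples.

\section{Counting isolated points}
\label{S:bezout}

\noindent
Fix generators $y_1,\dots,y_d$ of the ring $A$ that include the
$x_i^{\pm1}$, and view $V=\Spec A$ as a closed subscheme of
$\mathbf A^d_\Z$.
Unless stated otherwise, implied constants depend only on $A$, the $x_i$ and
choices of this kind.
The \emph{size} $\|f\|$ of $f\in A$ is the least $B\ge1$ for which $f$ is
given by an integer polynomial in the $y_l$ that has degree at most $B$ and
coefficients whose absolute values sum to at most $e^B$.
We have
\[
\|fg\|\le\|f\|+\|g\|
\qquad\text{and}\qquad
\|f_1+\dots+f_j\|\le\max_i\|f_i\|+\log j .
\]
The first part of the following lemma is standard.
The second part says that large generators cost little if they are only
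needed along a small hypersurface.

\begin{lemma}
\label{lem:bezout}
Let $\gq\subset A$ be an ideal generated by elements of size at most $B'$,
and let $f\in\gq$ be non-zero.
\begin{enumerate}
\item[(a)]
We have $\nu(\gq)\ll\|f\|\,B'^{\,r}$.
\item[(b)]
Let $J\subset\gq$ be an ideal generated by elements of size at most
$B\le B'$, and let $h\in A$ be non-zero with $h\gq\subset J$.
If $\|f\|$ and $\|h\|$ are at most $B^2$, then
\[
\nu(\gq)\ll\|f\|\,B^r+\|h\|\,B'^{\,r}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We use two additive functions $H$ and $\mu$ on effective cycles in
$\mathbf A^d_\Z$.

For an integral closed subscheme $Z$, let $H(Z)$ be the degree of its generic
fibre plus the height of its closure in $\mathbf P^d_\Z$, taken with respect
to $\OO(1)$ with the Fubini--Study metric.
By \cite[\S3.2]{BGS} this height is non-negative, and it equals
$\log p\cdot\deg Z$ if $Z$ lies over a prime $p$.
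Intersecting with a form $F$ multiplies it by $\deg F$ and adds the integral
of $\log\|F\|_{\mathrm{FS}}$ over $Z(\mathbf C)$.
It follows that $H(Z)\ge\log2$, that a closed point $\gm$ has
$H(\gm)=\log\#k(\gm)$, and that
\begin{equation}
\label{height}
H(\Div_Z\varphi)\le2\,\|\varphi\|\,H(Z)
\end{equation}
for every polynomial $\varphi$ that does not vanish on $Z$.

Let $\mathfrak Q\subset\Z[y_1,\dots,y_d]$ be the inverse image of $\gq$, and
put
\[
\mu(Z)=\sum_\gm e(\mathfrak Q,\OO_{Z,\gm})\log\#k(\gm).
\]
Here $\gm$ ranges over the isolated closed points of $V(\gq)$ that lie on
$Z$, and $e$ denotes the Samuel multiplicity.
We have $\mu(Z)=0$ if $Z\subset V(\gq)$ has positive dimension, and
$\mu(Z)\le H(Z)$ if $Z$ is a closed point.
In a regular local ring, the colength of a primary ideal is at most its
multiplicity, so we have $\nu(\gq)\le\mu(\mathbf A^d_\Z)$.
Multiplicities do not decrease when we divide out by a parameter in
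$\mathfrak Q$, so the associativity formula gives
\begin{equation}
\label{mult}
\mu(Z)\le\mu(\Div_Z\varphi)
\end{equation}
if $\dim Z\ge1$ and $\varphi\in\mathfrak Q$ does not vanish on $Z$.
For these facts see \cite[\S14, \S17]{Mat}.

Choosing a generator of $\gq$ on each component separately, we deduce from
\eqref{height} and \eqref{mult} by induction on the dimension that
\begin{equation}
\label{crude}
\mu(Z)\le(2B')^{\dim Z}H(Z)\qquad\text{for all }Z\subset V.
\end{equation}
In the same way we cut $\mathbf A^d_\Z$ by fixed equations of $V$ for as long
as possible.
This produces a sum of subschemes of $V$ that does not depend on $\gq$, and
applying \eqref{crude} to those different from $V$ we find
\[
\nu(\gq)\ll\mu(V)+B'^{\,r}.
\]
Part (a) now follows from $\mu(V)\le\mu(\Div_Vf)\ll\|f\|B'^{\,r}$.

For (b), we construct effective cycles $Y_j$ on $V$ of dimension
$j=r+1,r,\dots,1$, starting from $Y_{r+1}=V$, that have no component inside
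$V(fh)$ and satisfy
\begin{equation}
\label{cycles}
H(Y_j)\ll B^{r+1-j}
\qquad\text{and}\qquad
\mu(V)\le\mu(Y_j)+O(\|h\|B'^{\,r}).
\end{equation}
This suffices, as cutting $Y_1$ by $f$ gives
$\mu(Y_1)\le2\|f\|H(Y_1)\ll\|f\|B^r$.

Let $Z$ be a component of $Y_j$, with $j\ge2$.
Consider the prime divisors $W\subset Z$ that lie in $V(fh)$ but not in
$V(\gq)$, and let $\Sigma$ be the set of discrete valuations belonging to the
prime divisors above them in the normalization of $Z$.
Applying \eqref{height} to $fh$ we see that $\#\Sigma\ll B^{r+2}$.
As $\gq$ contains a unit of $\OO_{Z,W}$, we have $h\in J\OO_{Z,W}$.
For each $v\in\Sigma$, one of the given generators $g_v$ of $J$ therefore has
$v(g_v)\le v(h)$.
Since $fh$ lies in $J$, there is also a generator $g_0$ that does not vanish
on $Z$.

We take $\varphi=c_0g_0+\sum_{v\in\Sigma}c_vg_v$, with coefficients chosen
independently and uniformly among the polynomials
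\[
c+\sum_{l=1}^d\sum_{i=1}^L\epsilon_{l,i}\,y_l^i
\qquad(c\in\Z,\quad 0\le c<2^L,\quad\epsilon_{l,i}\in\{0,1\}).
\]
Such a polynomial lies in a given residue class modulo a given non-maximal
prime ideal with probability at most $2^{-L}$.
Indeed, either the residue ring contains $\Z$, or some $y_l$ is
transcendental over its prime field.
With the other coefficients fixed, the inequality $v(\varphi)>v(g_v)$
confines $c_v$ to one residue class modulo the ideal of $W$, and the
vanishing of $\varphi$ on $Z$ confines $c_0$ to one residue class modulo the
ideal of $Z$.
Neither ideal is maximal, as $j\ge2$.
Taking $L$ minimal with $2^L>\#\Sigma+1$, we obtain $\varphi\in J$ of size
$O(B)$ that is non-zero on $Z$ and has $v(\varphi)\le v(h)$ for all
$v\in\Sigma$.
Hence $\ord_W\varphi\le\ord_Wh$ for all $W$ as above.

The components of $\Div_Z\varphi$ inside $V(\gq)$ do not contribute to $\mu$.
The other components inside $V(fh)$ form a cycle bounded by $\Div_Zh$, so they
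contribute at most $2\|h\|(2B')^{j-1}H(Z)$.
We let $Y_{j-1}$ be the sum of the remaining parts of the cycles
$\Div_Z\varphi$, weighted by the multiplicities of the $Z$ in $Y_j$.
Then \eqref{cycles} holds for $j-1$.
\end{proof}

\section{Thickening along a derivation}
\label{S:thick}

\noindent
Let $E$ be the field of fractions of $A$, and $K$ the algebraic closure of
$\Q$ in $E$.
This is a number field, and we fix a non-zero $b\in A$ with
$b\,\OO_K\subset A$.
In this section we assume $r\ge1$.

There is a derivation $\partial$ of $E$ with $\partial A\subset A$ that has
$K$ as its field of constants.
To see this, identify a transcendence basis of $E$ with the functions
$\tau,e^\tau,e^{\tau^2},\dots,e^{\tau^{r-1}}$, which are algebraically
independent over $\mathbf C$.
The field they generate over $\Q$ is stable under $d/d\tau$ and has constant
field $\Q$.
The extension of $d/d\tau$ to $E$ then has constant field $K$, and we
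multiply it by a common denominator of the derivatives of the $y_l$.
Elements of $E$ are linearly independent over $K$ if and only if their
Wronskian with respect to $\partial$ is non-zero.

For a monomial $z=x^\lambda$ we put $p_i(z)=z^{-1}\partial^iz\in A$.
We have
\[
p_1(z)=\sum_j\lambda_j\,p_1(x_j)
\qquad\text{and}\qquad
p_{i+1}(z)=\partial p_i(z)+p_1(z)p_i(z).
\]
By induction, $p_i(z)$ is a polynomial in the $y_l$ of degree $O(i)$,
\emph{independently of $\lambda$}, and for $i\ge1$ we have
\begin{equation}
\label{logsize}
\|p_i(z)\|\ll i\log(2+i|\lambda|).
\end{equation}

Let $I$ be as in \eqref{ideal}, and write $U$ for the group generated by the
$u_i$.
All elements of $U$ are congruent to $1$ modulo $I$.
We define the \emph{$m$-th thickening} of $I$ as
\[
I_m=\{f\in A:\ \partial^jf\in I\text{ for }0\le j<m\}.
\]
By the Leibniz rule this is an ideal containing $I^m$.

\begin{lemma}
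\label{lem:lower}
Suppose that $U\not\subset K$, and that $m\ge1$ satisfies $m^3\le C$.
If $\gq\subset I_m$ is an ideal with the same radical as $I$, then
\[
\nu(I)\le\frac{\nu(\gq)}m+O(m\,C^r\log C).
\]
\end{lemma}

\begin{proof}
Let $u$ be a non-constant element among the $u_i$.
Then $\gamma=m!\,p_1(u)^m$ is non-zero, of size $O(m\log C)$.
For $0\le j<m$, the map $f\mapsto\partial^jf$ induces an injective $A$-linear
map $I_j/I_{j+1}\to A/I$.
It sends $(u-1)^j$ to $j!\,p_1(u)^j$, so its image contains $\gamma(A/I)$.

Let $R$ be the product of the local rings of $A/I$ at its isolated closed
points.
Localizing the chain $A=I_0\supset\dots\supset I_m\supset\gq$ at these points
gives $\nu(\gq)\ge m\log\#\gamma R$.
On the other hand, Lemma \ref{lem:bezout}(a) yields
\[
\log\#(R/\gamma R)\le\nu(I+\gamma A)\ll m\,C^r\log C.
\]
As $\nu(I)=\log\#\gamma R+\log\#(R/\gamma R)$, the lemma follows.
\end{proof}

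\noindent
The obvious elements $(u_i-1)^m$ of $I_m$ are too large to be of use on their
own.
In order to find smaller ones, we attach to $z\in U$ its normalized Taylor
series
\[
\sigma(z)=\sum_{i<m}p_i(z)\frac{T^i}{i!}\ \in\ E[T]/(T^m).
\]
The map $\sigma$ is multiplicative, and its values are congruent to $1$
modulo $T$.

\begin{lemma}
\label{lem:relation}
If $z_l\in U$ and $c_l\in A$ satisfy $\sum_lc_l\,\sigma(z_l)=0$, then
$\sum_lc_lz_l^{-1}$ lies in $I_m$.
\end{lemma}

\begin{proof}
We use the identity
$z\,\partial^jg=\sum_i(-1)^i\binom ji\partial^{j-i}(g\,\partial^iz)$.
For $z\in U$ and $g=cz^{-1}$ it gives
\[
\partial^j(cz^{-1})\equiv z\,\partial^j(cz^{-1})
=\sum_{i=0}^j(-1)^i\binom ji\,\partial^{j-i}\bigl(c\,p_i(z)\bigr)
\pmod I.
\]
Now sum over $l$, and note that $\sum_lc_lp_i(z_l)=0$ for all $i<m$.
\end{proof}

\begin{lemma}
\label{lem:main}
Let $2\le k\le m$ be integers with $m^3\le C$.
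Suppose that among the monomials $u^a=\prod_iu_i^{a_i}$ with $|a|\le k$ there
are $m$ that are linearly independent over $K$.
Then we have
\[
\nu(I)\ll\frac{(kC)^{r+1}}m+m^{r+2}C^r\log C.
\]
If moreover $g\in K^*$ satisfies $bg\in I$ and $\|bg\|\le kC$, then we have
\[
\nu(I)\ll\frac{(\|bg\|+m)\,(kC)^r}m+m^{r+2}C^r\log C.
\]
\end{lemma}

\begin{proof}
Let $z_1,\dots,z_m$ be the independent monomials.
Up to a unit, their Wronskian equals
\[
\Delta=\det\bigl(p_i(z_l)\bigr)_{0\le i<m,\ 1\le l\le m}.
\]
So $\Delta$ is non-zero, and the $\sigma(z_l)$ form an $E$-basis of
$E[T]/(T^m)$.
By Cramer's rule there are $m\times m$ matrices $M_1,\dots,M_t$ over $A$ with
\begin{equation}
\label{cramer}
\Delta\,\sigma(u_i^{-1}z_j)=\sum_l(M_i)_{jl}\,\sigma(z_l).
\end{equation}
By \eqref{logsize}, their entries and $\Delta$ have size $O(m^2\log C)$.
The matrix $\Delta^{-1}M_i$ describes multiplication by $\sigma(u_i^{-1})$,
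which is unipotent, so we have
\begin{equation}
\label{nilpotent}
(M_i-\Delta)^m=0.
\end{equation}

Let $\mathbf z$ be the column vector with entries $z_l^{-1}$, and let $J$ be
the ideal generated by the entries of the $t$ vectors
$\Delta u_i\mathbf z-M_i\mathbf z$.
These generators have size $O(kC)$.
By \eqref{cramer} and Lemma \ref{lem:relation}, they lie in $I_m$.
Modulo $J$, the vector $\mathbf z$ is an eigenvector of $M_i$ with eigenvalue
$\Delta u_i$.
As its entries are units, \eqref{nilpotent} implies
\[
\Delta^m(u_i-1)^m\in J\qquad\text{for }i=1,\dots,t.
\]
In particular, one of the generators $f$ of $J$ is non-zero.

Let $\gq$ be the ideal generated by $J$ and the elements $(u_i-1)^m$.
It is contained in $I_m$ and has the same radical as $I$.
The element $h=\Delta^m$ has size $O(m^3\log C)$ and satisfies
$h\gq\subset J$.
We apply Lemma \ref{lem:bezout}(b), taking for $B$ and $B'$ suitable constant
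multiples of $kC$ and $mC$, and find
\[
\nu(\gq)\ll\|f\|\,(kC)^r+m^{r+3}C^r\log C.
\]
As $\|f\|\ll kC$, Lemma \ref{lem:lower} gives the first estimate.

For the second, note that $\partial g=0$, so the derivatives of $b^mg$ of
order less than $m$ are multiples of $bg$.
Thus $b^mg$ lies in $I_m$.
We add it to the generators of $J$, and repeat the argument with $f=b^mg$.
\end{proof}

\section{Proof of Theorem \ref{thm:power}}
\label{S:power}

\noindent
We need to know when the monomials in Lemma \ref{lem:main} fail to be
independent.
Fix a normal projective variety over $K$ with function field $E$, together
with a projective embedding.
For $z\in E^*$, let $\deg z$ be the degree of its divisor of poles, which is
also the degree of its divisor of zeroes.
For $r=0$ we put $\deg z=0$.
The function $\lambda\mapsto\deg x^\lambda$ is a weighted $\ell^1$-norm of
the divisor of $x^\lambda$.
It is therefore a seminorm on $\Z^n$, and it vanishes exactly when
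$x^\lambda$ is constant.

The next lemma is a weak form of the bound for unit equations of Voloch
\cite{Vol} and of Brownawell and Masser \cite{BM}, and its proof is their
Wronskian argument.

\begin{lemma}
\label{lem:unit}
Let $r\ge1$, and let the monomials $z_0,\dots,z_M$ form a minimal linearly
dependent set over $K$.
Then we have $\deg(z_l/z_0)\ll M^2$ for all $l$.
\end{lemma}

\begin{proof}
Write $z_0=\sum_{l\ge1}c_lz_l$ with $c_l\in K^*$.
Differentiation yields the equations
\[
\sum_{l=1}^M p_i(z_l)\,\frac{c_lz_l}{z_0}=p_i(z_0)\qquad(0\le i<M).
\]
This system has non-zero determinant, since $z_1,\dots,z_M$ are independent.
By Cramer's rule, $c_lz_l/z_0$ is a quotient of two polynomials in
$y_1,\dots,y_d$ of degree $O(M^2)$.
The divisor of poles of such a polynomial has degree $O(M^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:power}]
The hypothesis implies that $r\ge1$ and $\deg x^\lambda\gg|\lambda|$.
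By Lemma \ref{lem:bezout}(a) we may assume that $C$ is large.
Put $k=\lfloor C^\eta\rfloor$ and $m=k^{r+2}$, so that $m^3\le C$, and
consider the $m$ monomials $u_1^{a_1}\cdots u_{r+2}^{a_{r+2}}$ with
$0\le a_i<k$.

If they are linearly independent over $K$, then Lemma \ref{lem:main} gives
\[
\nu(I)\ll\frac{C^{r+1}}k+k^{(r+2)^2}C^r\log C\ll C^{r+1-\eta}\log C.
\]
If not, Lemma \ref{lem:unit} provides an element $x^\lambda\ne1$ of $U$ with
$|\lambda|\ll m^2$.
Then $x^\lambda-1$ is a non-zero element of $I$ of size $O(m^2)$, and Lemma
\ref{lem:bezout}(a) gives $\nu(I)\ll m^2C^r\le C^{r+2/3}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:line}]
Take $A=\Z[X,1/(X^3-X)]$, with units $X$, $X+1$ and $X-1$, and let the $u_i$
be their $N$-th powers.
Then we have $A/I=R_N$.
This ring is finite, as it is a finitely generated $\Z$-module and no complex
number satisfies $|X|=|X+1|=|X-1|=1$.
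Now apply Theorem \ref{thm:power} with $r=1$ and $C=N$.
\end{proof}

\section{Constant monomials}
\label{S:constants}

\noindent
In the presence of constants, a monomial of small degree can have large
complexity.
To deal with this we use two known results on a finitely generated group
$\Gamma\subset\Gm^s(K)$.
We call a subset of $\Gamma$ \emph{thin} if it lies in a finite union of
translates of proper algebraic subgroups of $\Gm^s$.

By the theorem of Laurent \cite{Lau}, the zeroes in $\Gamma$ of a non-zero
polynomial form a thin set.
The theorem of Levin \cite{Lev} concerns non-constant coprime polynomials
$P,Q\in K[Y_1,\dots,Y_s]$ that do not both vanish at the origin.
It states that for every $\delta>0$, all $c\in\Gamma$ outside a thin set
satisfy
\begin{equation}
\label{levin}
\sum_v\max\bigl\{0,\ -\log\max(|P(c)|_v,|Q(c)|_v)\bigr\}
\le\delta\max_i\mathrm{ht}(c_i).
\end{equation}
Here $v$ ranges over the places of $K$, and the absolute values are
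normalized as in the definition of the absolute logarithmic height
$\mathrm{ht}$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that we have a sequence of tuples $(u_1,\dots,u_t)$ with
$C\to\infty$ for which $\nu(I)/C^{r+1}$ stays bounded away from zero.
We may pass to subsequences, and we assume that $t$ is fixed.
We may also apply a fixed element of $\mathrm{GL}_t(\Z)$ to all tuples, as
this preserves $I$ and changes $C$ by a bounded factor.

By a diagonal argument we can arrange that for each $a\in\Z^t$, the degree of
$u^a$ is either bounded or tends to infinity.
The $a$ of the first kind form a saturated subgroup $L\subset\Z^t$, and after
a change of basis we have $L=\Z^s\times0$.
Monomials of bounded degree have only finitely many possible divisors.
We can therefore assume that
\[
u_i=w_i/c_i\qquad(1\le i\le s)
\]
for fixed monomials $w_i$ and varying constant monomials $c_i$ of complexity
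$O(C)$.
The points $c=(c_1,\dots,c_s)$ lie in a finitely generated group
$\Gamma\subset\Gm^s(K)$.

Our sequence meets every thin set only finitely often.
Indeed, otherwise there is $a\ne0$ in $\Z^s$ for which $c^a$ takes a single
value infinitely often.
For these terms $u^a-1$ is a fixed non-zero element of $I$, and Lemma
\ref{lem:bezout}(a) gives the contradiction $\nu(I)\ll C^r$.

Let $\gp\subset K[Y_1^{\pm1},\dots,Y_s^{\pm1}]$ be the prime ideal of
relations between the $w_i$, and let $\kappa$ be its height.
Put $A'=\OO_KA$, so that $bIA'\subset I$.
As $w_i-c_i=c_i(u_i-1)$ lies in $I$, we have
\begin{equation}
\label{value}
P(c)\in IA'\qquad\text{for all }P\in\gp\cap\OO_K[Y_1,\dots,Y_s].
\end{equation}

\medskip\noindent
{\bf The case $\kappa\le1$.}
Choose $s-\kappa$ indices $i\le s$ for which the $w_i$ are algebraically
independent, and let $\Theta$ consist of these and the indices $i>s$.
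Then $\Theta$ has $t-\kappa\ge r+1$ elements.
In particular some $u_i$ is non-constant, so we have $r\ge1$.

Fix an integer $k\ge2$.
We claim that for almost all terms of the sequence, the monomials
$\prod_{i\in\Theta}u_i^{a_i}$ with $0\le a_i<k$ are linearly independent over
$K$.
If not, the same set of exponents gives a minimal dependent set infinitely
often.
By Lemma \ref{lem:unit} their differences lie in $L$, so they agree in the
places $i>s$.
The dependence then yields an algebraic relation between the chosen $w_i$,
which is impossible.

For $\kappa=0$ we apply the first estimate of Lemma \ref{lem:main} with
$m=k^{r+2}$.
For $\kappa=1$ we fix a non-zero $P$ as in \eqref{value}.
By Laurent's theorem, $g=P(c)$ is non-zero for almost all terms.
We have $bg\in I$ and $\|bg\|=O(C)$, so for large $k$ we can apply the second
estimate with $m=k^{r+1}$.
In both cases we obtain
\[
\limsup\ \nu(I)/C^{r+1}=O(1/k),
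\]
with a constant independent of $k$.
For large $k$ this is a contradiction.

\medskip\noindent
{\bf The case $\kappa\ge2$.}
Take a non-zero $P\in\gp$.
The cone at a vertex of its Newton polytope is strictly convex and rational,
so it lies in the cone spanned by a basis of $\Z^s$.
After a change of basis of $L$ and multiplication by a monomial in the $Y_i$,
we may thus assume that $P$ is a polynomial with $P(0)\ne0$.
As $\gp$ has height at least $2$, it contains a polynomial $Q$ coprime to
$P$.
We scale both to have coefficients in $\OO_K$.

The constant monomials generate over $\OO_K$ a ring of $S$-integers
$\OO_S\subset A'$.
Let $\delta>0$.
For almost all terms we have $P(c)\ne0$, and \eqref{levin} shows that the
index $z$ of the ideal $(P(c),Q(c))$ in $\OO_S$ satisfies
$\log z\ll\delta C$.
The integer $z$ lies in this ideal, so \eqref{value} gives $bz\in I$.
Lemma \ref{lem:bezout}(a) now yields
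\[
\nu(I)\ll(1+\delta C)\,C^r,
\]
and for small $\delta$ this is again a contradiction.
\end{proof}

\section{Further examples}
\label{S:examples}

\noindent
The first example shows what the hypotheses of our theorems are for.

\begin{example}
Take $A=\Z[\frac16,X_1^{\pm1},\dots,X_r^{\pm1}]$, with units
$X_1,\dots,X_r,2,3$.
For the $r+1$ monomials $X_1^N,\dots,X_r^N,6^N$ we have
$\nu(I)=N^r\log(6^N-1)$, so Theorem \ref{thm:main} fails for $t=r+1$.
For the $r+2$ monomials $X_1^N,\dots,X_r^N,2^N,3^N$ we have
\[
\nu(I)=N^r\log\gcd(2^N-1,3^N-1).
\]
A power saving in Theorem \ref{thm:main} for a single value of $r$ would
therefore give one in the original theorem of Bugeaud, Corvaja and Zannier.
\end{example}

\noindent
Since the subgroup is arbitrary, Theorem \ref{thm:main} also bounds ordinary
greatest common divisors in which the bases vary.

\begin{example}
Take $A=\Z[X,1/(2X(X+1))]$, with units $2$, $X$ and $X+1$, and consider the
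monomials $2^{-N}X$, $X^N$ and $(X+1)^N$.
The first equation sets $X$ equal to $2^N$, and we find
\[
\log\gcd\bigl(2^{N^2}-1,\ (2^N+1)^N-1\bigr)=o(N^2).
\]
Here the numbers $2^N+1$ do not lie in a finitely generated group.
\end{example}

\noindent
We do not expect the exponent in Theorem \ref{thm:power} to be optimal, but
for the rings $R_N$ it cannot be lowered below $1$.

\begin{example}
As noted in \cite{CDW}, the golden ratio $\rho$ satisfies $\rho+1=\rho^2$ and
$\rho-1=\rho^{-1}$, so $R_N$ surjects onto $\Z[\rho]/(\rho^N-1)$.
Together with Corollary \ref{cor:line} this gives
\[
N\log\rho-O(1)\ \le\ \log\#R_N\ \ll\ N^{19/10}\log N.
\]
We do not know the true order of growth.
\end{example}

\end{document}
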